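\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\dcc}{d_{\textup{cc}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
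\numberwithin{equation}{section}

\begin{document}

\title{Almost translations and a ball-box theorem\\ for arbitrary Lipschitz vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cH$ be any family of $L$-Lipschitz vector fields in $\R^n$, bounded at one point. We prove that every control ball of radius $r\le 1/(CL)$ lies in a slightly bent rectangular box, which in turn lies in the concentric ball of radius $Cr$. The constant $C$ depends only on $n$. No rank, involutivity or doubling condition is assumed, and Lipschitz continuity cannot be weakened. We deduce a Chow theorem and a volume formula in which no commutators appear. We also show that small balls are always Lipschitz submanifolds, and that an orbit with its metric topology is a $C^1$ submanifold if and only if it is locally compact. The proof is topological and applies to path connected sets of homeomorphisms which are close to translations.
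\end{abstract}

\tableofcontents

\section{Introduction and main results}

The subject of this paper is the shape of the control balls of a family of vector fields about which nothing is known except Lipschitz continuity. Commutators are not available in such generality. We replace them with a topological construction which uses a single feature of the flows: for short times they are \emph{almost translations}.

Let $\cH$ be a nonempty family, finite or not, of vector fields in $\R^n$. Our only assumption is that, for some $L>0$,
\begin{equation}\label{lip}
|X(y)-X(z)|\le L|y-z|\quad\text{for all $X\in\cH$, $y,z\in\R^n$},\qquad \sup_{X\in\cH}|X(0)|<\infty .
\end{equation}
For $r\ge0$ put
\[
\cG_r:=\Big\{e^{t_1X_1}\cdots e^{t_JX_J}: J\ge1,\ X_j\in\cH,\ \sum_j|t_j|\le r\Big\}.
\]
The Franchi--Lanconelli distance \cite{FL} is $d(x,y):=\inf\{r: y\in\cG_rx\}\in[0,\infty]$. We write $B(x,r):=\{y:d(x,y)<r\}$ for its balls and $\tau_d$ for its topology. The \emph{orbit} of $x$ is the set of points at finite distance from $x$. We shall see that $d$ equals the distance $\dcc$ defined by subunit curves, so that all our statements apply to the usual Carnot--Carath\'eodory balls; see Section~\ref{prelim}.

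\begin{definition}[Boxes]\label{box}
Let $0<\eta\le 1/2$. An \emph{$\eta$-box centered at $x$} is a set $P=\Phi(Q)$, where
\[
Q=\prod_{k=1}^n[-\rho_k,\rho_k],\quad \rho_1\ge\dots\ge\rho_n\ge0,\qquad \Phi(\xi)=x+U(\xi+\psi(\xi)).
\]
Here $U$ is orthogonal, $\psi:\R^n\to\R^n$ is $\eta$-Lipschitz, $\psi(0)=0$, and each component $\psi_k$ depends only on $\xi_1,\dots,\xi_{k-1}$.
\end{definition}

The map $\Phi$ is a bi-Lipschitz homeomorphism of $\R^n$ which preserves Lebesgue measure. Our main result is the following.

\begin{theorem}[Ball-box theorem]\label{main}
For every $n\ge1$ and $\eta\in(0,1/2]$ there is $C=C(n,\eta)$ with the following property. If $\cH$ satisfies \eqref{lip}, $x\in\R^n$ and $0<r\le 1/(CL)$, then there is an $\eta$-box $P$ centered at $x$ such that
\[
B(x,r)\subset P\subset B(x,Cr).
\]
\end{theorem}

Some sides of $P$ may vanish, so orbits of positive codimension are allowed. The constant involves no measure of nondegeneracy and no higher derivatives. For this reason the theorem is, as far as we know, new for smooth fields as well. It applies with one and the same constant to infinitely degenerate fields, to multi-parameter families $\{\lambda_1X_1,\dots,\lambda_mX_m\}$ with unrelated weights $\lambda_j\in[0,1]$, and to the subunit balls of every nonnegative matrix with bounded second derivatives. In all these cases $B(x,r)$ can be contracted to a point inside $B(x,Cr)$, in the Euclidean topology. Even this consequence fails for every concave modulus of continuity weaker than the Lipschitz one; see Example~\ref{circle}.

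The theorem leads to a controllability criterion and to a volume formula, in which displacements play the part usually played by commutators. For nonzero $v_1,\dots,v_n\in\R^n$ let $\theta(v):=|\det(v_1,\dots,v_n)|/(|v_1|\cdots|v_n|)$, and set
\[
\Lambda(x,r):=\sup\big\{|\det(v_1,\dots,v_n)|:\ v_j\ne0,\ x+v_j\in B(x,r),\ \theta(v)\ge 1/2\big\},
\]
with $\sup\varnothing=0$. We denote by $|S|$ the outer Lebesgue measure of a set $S$.

\begin{theorem}\label{volume}
There is $C=C(n)$ such that the following holds for every $\cH$ satisfying \eqref{lip}, every $x\in\R^n$ and every $r>0$.
\begin{itemize}
\item[(i)] Let $v_1,\dots,v_n$ be nonzero vectors with $x+v_j\in B(x,r)$ and $\theta(v)\ge CLr$. Then $B(x,Cr)$ contains the Euclidean ball with center $x$ and radius $C^{-1}\theta(v)\min_j|v_j|$, and $|B(x,Cr)|\ge C^{-1}|\det(v_1,\dots,v_n)|$.
\item[(ii)] If $CLr\le1$, then $C^{-1}\Lambda(x,r/C)\le|B(x,r)|\le C\Lambda(x,Cr)$.
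\end{itemize}
\end{theorem}

In particular, $x$ is an interior point of all balls $B(x,r)$ if and only if the hypothesis of (i) can be met for arbitrarily small $r$. Two further applications, on the continuity of $d$ and on its stability, are given in Corollaries~\ref{steinhaus} and~\ref{stable}.

Our last theorem concerns orbits. Montanari and Morbidelli \cite{MMorbits} proved that an orbit with the topology $\tau_d$ is a $C^1$ submanifold when the fields are $C^1$, horizontally regular and $s$-involutive. In the closing remark of that paper they asked what can be said of Lipschitz fields with no involutivity at all. In \cite[Remark~1.2]{MMfrob} they also asked whether, for Lipschitz fields, subunit curves can leave an orbit. We answer the second question, describe the small balls in complete generality, and determine exactly when the regularity found in \cite{MMorbits} holds.

\begin{theorem}\label{orbits}
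Let $\cH$ satisfy \eqref{lip}.
\begin{itemize}
\item[(i)] For each $x$ there are $r_x>0$ and a Lipschitz graph $\Sigma_x$, of some dimension $p_x$ and strictly differentiable at $x$, such that $B(x,r)$ is a relatively open subset of $\Sigma_x$ for $0<r\le r_x$.
\item[(ii)] We have $d=\dcc$. In particular, every subunit curve is contained in an orbit.
\item[(iii)] For an orbit $\cO$ the following are equivalent: \textup{(a)} $(\cO,\tau_d)$ is a $C^1$ immersed submanifold; \textup{(b)} $(\cO,\tau_d)$ is locally compact; \textup{(c)} $p_x$ is constant on $\cO$.
\end{itemize}
\end{theorem}

The regularity in (i) and in (iii) is optimal; see Examples~\ref{crease} and~\ref{exactlyC1}. A finite family of locally Lipschitz fields satisfies \eqref{lip} after multiplication by a cutoff function, so our results also describe the small balls of such a family.

Let us outline the proof of Theorem~\ref{main}. If $g\in\cG_r$, then $g-\id$ has Lipschitz constant at most $e^{Lr}-1$. Composing flows therefore amounts to adding displacements, up to a small relative error. The difficulty is that the error made along a long side of the box can be much larger than a short side, and that $B(x,2r)$ can be much larger than $B(x,r)$. We find the sides one at a time, starting from the longest. Suppose that $k$ directions have been covered by a continuous $k$-parameter family of flows. Call the remaining directions vertical, and let $w$ be the largest vertical gap between this family and a suitably enlarged ball. We prove two facts about the same number $w$. First, the ball lies within $O(w)$ of an almost flat Lipschitz graph (Lemma~\ref{graph}). Second, there is a path of flows which moves the center by $w$ in a vertical direction and never moves it by more than $2w$ (Lemma~\ref{vertical}). This path supplies the next direction. It is obtained by running eight times along a loop and cancelling the horizontal motion by means of Browder's continuation theorem.

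We end the introduction with an account of earlier work. The classical ball-box theorems are those of Nagel, Stein and Wainger \cite{NSW} for smooth H\"ormander fields and of Fefferman and Phong \cite{FP} for smooth subelliptic operators. Uniform and multi-parameter versions, under finite type or integrability conditions, are due to Tao and Wright \cite{TW}, Street \cite{Street}, and Stovall and Street \cite{SS}. Nonsmooth fields with a rank or involutivity condition on their commutators are treated in \cite{BBP,KV,MMballs,MMjacobi,MMstep}. Without commutators, results are known for special structures: diagonal fields \cite{FL,Franchi,SW}, certain continuous bundles of corank one \cite{Tureli}, and the continuous fields of filiform type of Eriksson-Bique and Le Donne \cite{EL}. In their own settings these works give explicit side lengths, and often the doubling property, which is false under \eqref{lip} alone. Sufficient conditions for the controllability of Lipschitz fields have been given through set-valued brackets \cite{RS,FGR}, in corank one \cite{Storozhuk}, and through a degree hypothesis on compositions of flows \cite{ALN}.

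Our method has precedents outside this field. Fixed point arguments are used in Goto's proof \cite{Goto} of Yamabe's theorem \cite{Yamabe} that an arcwise connected subgroup of a Lie group is a Lie subgroup. Theorem~\ref{abstract} below may be seen as a nonlinear, quantitative counterpart of that theorem for $\R^n$. For exact translations, compare the results on sums of continua in \cite{BJJ}. The principle that ambient homogeneity forces regularity appears in \cite{RSS}.

\section{Preliminaries}\label{prelim}

We denote by $D^k(\rho)$ the closed Euclidean ball of radius $\rho\ge0$ about the origin of $\R^k$, and by $e_1,\dots,e_n$ the standard basis of $\R^n$.

\paragraph{Subunit curves.}
Let $K(y)$ be the closed convex hull of $\{\pm X(y):X\in\cH\}$. An absolutely continuous curve $\gamma:[0,\ell]\to\R^n$ is \emph{subunit} if $\dot\gamma\in K(\gamma)$ almost everywhere. The infimum of the times $\ell$ in which $x$ can be joined to $y$ by such a curve is $\dcc(x,y)$. Clearly $\dcc\le d$. The standard distance of $X_1,\dots,X_m$ corresponds to the family $\{\sum u_jX_j:|u|\le1\}$. The Fefferman--Phong distance of a nonnegative symmetric matrix $A(y)$ corresponds to $\{A^{1/2}u:|u|\le1\}$. This family satisfies \eqref{lip} if $A$ is $C^2$ with bounded second derivatives, since $A^{1/2}$ is then Lipschitz \cite[Theorem~5.2.3]{SV}.

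With $\mu(x):=\sup_{X\in\cH}|X(x)|$, Gronwall's inequality gives
\begin{equation}\label{size}
|g(x)-x|\le\mu(x)\,re^{Lr}\qquad\text{for all $g\in\cG_r$.}
\end{equation}
Thus $\tau_d$ is at least as fine as the Euclidean topology.

\paragraph{Almost translations.}
The homeomorphisms of $\R^n$ form a topological group under locally uniform convergence. For a homeomorphism $g$ let
\[
\delta(g):=\Lip(g-\id),\qquad [g]:=g(0).
\]
From $gh-\id=(g-\id)\circ h+(h-\id)$ we get
\begin{equation}\label{submult}
1+\delta(gh)\le(1+\delta(g))(1+\delta(h)).
\end{equation}
If $X\in\cH$ and $u(t)=e^{tX}y-e^{tX}z$, then $|\dot u(t)|\le Le^{L|t|}|y-z|$. Hence $\delta(e^{tX})\le e^{L|t|}-1$, and
\begin{equation}\label{flows}
\delta(g)\le e^{Lr}-1\qquad\text{for all $g\in\cG_r$.}
\end{equation}

We shall use three rules of computation:
\begin{align}
\big|[gh]-[g]-[h]\big|&\le\eps\big|[h]\big| &&\text{if $\delta(g)\le\eps$,}\label{sum}\\
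\big|[g^{-1}h]-([h]-[g])\big|&\le\eps\big|[h]-[g]\big| &&\text{if $\delta(g^{-1})\le\eps$,}\label{diff}\\
\big|[gh^j]-[g]-j[h]\big|&\le|j|\,\eps\big|[h]\big| &&\text{if $j\in\mathbb Z$ and $\delta(gh^i)\le\eps$ for $|i|\le|j|$.}\label{power}
\end{align}
The first is the Lipschitz bound for $g-\id$ at the points $[h]$ and $0$. The second is the bound for $g^{-1}-\id$ at $[h]$ and $[g]$. The third follows by applying the first to the pairs $(gh^i,h)$ and adding. Note that the errors do not grow with $|[g]|$.

For a set $\A$ of homeomorphisms, $\A^N$ is the set of products of $N$ elements of $\A$, and $[\A]:=\{[g]:g\in\A\}$. We call $\A$ \emph{admissible} if $\id\in\A=\A^{-1}$, $\A$ is path connected and $[\A]$ is bounded. Each $\cG_r$ is admissible: an element is joined to the identity by shrinking all its times to zero.

\paragraph{Fixed points.}
Browder's theorem \cite{Browder} states the following; see also \cite{Solan}. If $K\subset\R^k$ is nonempty, compact and convex, and $f:[0,T]\times K\to K$ is continuous, then $\{(t,\xi):f(t,\xi)=\xi\}$ has a connected subset which projects onto $[0,T]$.

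\begin{lemma}\label{lift}
Let $Q=\prod_{i=1}^k[-\rho_i,\rho_i]$ with $\rho_i\ge0$, let $M\ge1$, and let $F:7MQ\to\R^k$ be continuous with $F(\xi)-\xi\in Q$ for all $\xi$.
\begin{itemize}
\item[(i)] If $q\in6MQ$, then the equation $F(\xi)=q$ has a solution, and every solution lies in $q+Q$.
\item[(ii)] Let $c:[0,T]\to6MQ$ be continuous and let $\alpha>0$. There is a path $(t(\tau),\xi(\tau))$, $0\le\tau\le1$, in $[0,T]\times7MQ$ such that $t(0)=0$, $t(1)=T$ and $|F(\xi(\tau))-c(t(\tau))|\le\alpha$ for all $\tau$. Moreover $F(\xi(0))=c(0)$ and $F(\xi(1))=c(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply Brouwer's theorem to the self-map $\xi\mapsto q+\xi-F(\xi)$ of $7MQ$. For (ii), apply Browder's theorem to $f(t,\xi)=c(t)+\xi-F(\xi)$. It gives exact solutions $(0,\xi^0)$ and $(T,\xi^1)$ in the same component of $\{(t,\xi):|F(\xi)-c(t)|<\alpha\}$. This set is relatively open in a convex set, so its components are path connected.
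\end{proof}

\paragraph{Graphs and submanifolds.}
A \emph{Lipschitz graph} of dimension $p$ is the graph $\Sigma$ of a Lipschitz map $f:V\to V^\perp$, where $V\subset\R^n$ is a $p$-dimensional subspace. We call $\Sigma$ \emph{strictly differentiable} at $x\in\Sigma$ if there is a $p$-dimensional subspace $T$ such that
\[
\dist(y-z,T)=o(|y-z|)\qquad\text{as $y,z\to x$ in $\Sigma$.}
\]
The difference quotients of $f$ are bounded, so $T$ projects onto $V$ and is the graph of a linear map $A$. It follows that $f(a)-f(b)-A(a-b)=o(|a-b|)$ as $a,b$ tend to the projection of $x$. If this holds at each point of an open set, then $f$ is $C^1$ there. As in \cite{MMorbits}, the connected space $(\cO,\tau_d)$ is called a \emph{$C^1$ immersed submanifold} if each point has a $\tau_d$-open neighborhood which is a $C^1$ graph over an open set and on which $\tau_d$ is the Euclidean topology.

Suppose that an $\eta$-box $P=\Phi(Q)$ has exactly $p$ nonzero sides. Then it has Hausdorff dimension $p$ and is a neighborhood of its center in $\Sigma:=\Phi(\R^p\times\{0\})$. The first $p$ components of $\xi+\psi(\xi)$ define a bi-Lipschitz homeomorphism of $\R^p$. Hence $\Sigma$ is a Lipschitz graph over $V:=U(\R^p\times\{0\})$. Since $\Phi^{-1}$ is $2$-Lipschitz,
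\begin{equation}\label{flat}
\dist(y-z,V)\le2\eta|y-z|\qquad\text{for all $y,z\in\Sigma$.}
\end{equation}

\section{Almost translations and the construction of boxes}

In this section we prove a statement which does not mention vector fields. Fix $\eta\in(0,1/2]$ and put
\[
\kappa:=10^4n,\qquad M_k:=\kappa^{n-k}\lceil1/\eta\rceil,\qquad N_k:=(100M_0)^k\qquad(0\le k\le n).
\]

\begin{theorem}\label{abstract}
Let $\A$ be admissible, with $\delta(g)\le1/(100M_0)$ for all $g\in\A^{N_n}$. Then there is an $\eta$-box $P$ centered at the origin such that $[\A]\subset P\subset[\A^{N_n}]$.
\end{theorem}

Theorem~\ref{main} follows with $C=200M_0N_n$. Indeed, translate $x$ to the origin and take $\A=\cG_r$. Then $\A^{N_n}\subset\cG_{N_nr}$, so \eqref{flows} gives the required bound on $\delta$ when $CLr\le1$. Moreover $B(0,r)\subset[\A]$ and $[\A^{N_n}]\subset B(0,Cr)$.

\subsection{Rough charts and their thickness}

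When $k$ is fixed we write $y=(y',y'')\in\R^k\times\R^{n-k}$.

\begin{definition}[Rough charts]
Let $\A$ be admissible, let $1\le k\le n$, and let $M,N$ be positive integers. A \emph{$k$-chart of type $(M,N)$} for $\A$ consists of a rectangle $Q=\prod_{i=1}^k[-\rho_i,\rho_i]$, with $\rho_1\ge\dots\ge\rho_k\ge0$, and a continuous map $\Gamma:7MQ\to\A^N$ with $\Gamma(0)=\id$. Setting
\[
E(\xi):=[\Gamma(\xi)],\qquad R:=Q\times D^{n-k}(\rho_k),
\]
we require that
\begin{equation}\label{chart}
[\A]\subset R\qquad\text{and}\qquad E(\xi)-(\xi,0)\in R\quad\text{for all $\xi\in7MQ$.}
\end{equation}
\end{definition}

The map $E$ is our substitute for the almost exponential maps of \cite{NSW,MMorbits}. It is merely continuous and need not be injective. However, Lemma~\ref{lift} applies to $F(\xi)=E(\xi)'$.

For the rest of this subsection we assume that
\begin{equation}\label{standing}
\begin{gathered}
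\text{$\A$ has a $k$-chart of type $(M,N)$, where $k<n$ and $\kappa$ divides $M$,}\\
\delta(g)\le\eps:=\frac1{100M}\quad\text{for all $g\in\A^{100MN}$.}
\end{gathered}
\end{equation}
All the maps to which we apply \eqref{sum}--\eqref{power} belong to $\A^{100MN}$. We abbreviate $\rho:=\rho_k$ and note that $D^k(\rho)\subset Q$. Define
\[
\cB:=\A\cup\Gamma(MQ),\qquad \cS:=\big\{h\in\cB^{-1}\cB:|[h]|\le M\rho\big\},\qquad \cC:=\{bh:b\in\cB,\ h\in\cS\}.
\]
Then $\id\in\cB\subset\cC\subset\A^{3N}$, and $[\cB]\subset(M+1)Q\times D^{n-k}(\rho)$ by \eqref{chart}. The \emph{thickness} of the chart is
\begin{equation}\label{thick}
w:=\sup\big\{|E(\xi)-[g]|:\ g\in\cC,\ \xi\in7MQ,\ E(\xi)'=[g]'\big\}.
\end{equation}

\begin{lemma}\label{enlarged}
The set $\cC$ is path connected, $[\cC]\subset4MQ\times D^{n-k}(5\rho)$, and $0\le w\le6\rho$.
\end{lemma}

\begin{proof}
The set $\cB$ is the union of two path connected sets containing $\id$. Let $h=b_1^{-1}b_2\in\cS$, with $b_1,b_2\in\cB$. Then $\cB h$ is path connected and meets $\cB$ at $b_2$. Thus $\cC$ is path connected.

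By \eqref{sum}, $|[bh]-[b]-[h]|\le\eps M\rho\le\rho$ for all $b\in\cB$. The choice $b=b_1$ gives $|[h]''|\le3\rho$. For general $b$ we then get $|[bh]''|\le5\rho$ and $[bh]'\in(2M+2)Q\subset 4MQ$. Since $|E(\xi)''|\le\rho$, it follows that $w\le6\rho$. Finally, the pair $g=\id$, $\xi=0$ is allowed in \eqref{thick}.
\end{proof}

The next lemma says that the thickness controls the distance from a Lipschitz graph. The reason is that a steep displacement could be repeated until the image of $E$ left the slab $|y''|\le\rho$.

\begin{lemma}\label{graph}
There is $\sigma:\R^k\to\R^{n-k}$ with $\sigma(0)=0$ and $\Lip\sigma\le24n/M$ such that
\[
|y''-\sigma(y')|\le2nw\qquad\text{for all $y\in[\cB]$.}
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $b_1,b_2\in\cB$ and $v:=[b_2]-[b_1]$. We claim that
\begin{equation}\label{slope}
|v''|\le w+\frac{12}M|v|.
\end{equation}
This is clear if $v=0$. It is also clear if $|v|\ge M\rho/4$, since $|v''|\le2\rho$. Assume then $0<|v|<M\rho/4$, and put $h:=b_1^{-1}b_2$ and $u:=[h]$. By \eqref{diff}, $|u-v|\le\eps|v|$. Hence $0<|u|\le2|v|\le M\rho/2$ and $h\in\cS$. The integer $J:=\lfloor M\rho/(2|u|)\rfloor$ is positive and satisfies
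\[
M\rho/4\le J|u|\le M\rho/2 .
\]

We construct $\xi^0=0,\xi^1,\dots,\xi^J\in MQ$ with $|E(\xi^j)'|\le j(1+\eps)|u|$. Given $\xi^j$ with $j<J$, let $y^j:=[\Gamma(\xi^j)h]$. By \eqref{sum},
\[
|y^j-E(\xi^j)-u|\le\eps|u| .
\]
Therefore $|(y^j)'|\le(j+1)(1+\eps)|u|\le(M-1)\rho$, and Lemma~\ref{lift}(i) provides $\xi^{j+1}\in MQ$ with $E(\xi^{j+1})'=(y^j)'$. Since $\Gamma(\xi^j)h\in\cC$, the definition of $w$ gives $|E(\xi^{j+1})-y^j|\le w$. Thus
\[
|E(\xi^{j+1})-E(\xi^j)-u|\le w+\eps|u|\qquad(0\le j<J).
\]
We add these inequalities and use $E(0)=0$ and $|E(\xi^J)''|\le\rho$. The result is
\[
|u''|\le\frac\rho J+w+\eps|u|\le w+\Big(\frac4M+\eps\Big)|u| .
\]
Hence $|v''|\le w+(8/M+3\eps)|v|$, which implies \eqref{slope}.

\emph{Step 2.} Since $M\ge24$ and $|v|\le|v'|+|v''|$, estimate \eqref{slope} gives
\[
|y''-z''|\le2w+\frac{24}M|y'-z'|\qquad\text{for all $y,z\in[\cB]$.}
\]
For $k<i\le n$ and $q\in\R^k$ we use McShane's formula
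\[
s_i(q):=\inf_{z\in[\cB]}\Big(z_i+\frac{24}M|q-z'|\Big).
\]
The function $s_i$ is $(24/M)$-Lipschitz, and $0\le y_i-s_i(y')\le2w$ for $y\in[\cB]$. In particular $-2w\le s_i(0)\le0$. So $\sigma_i:=s_i-s_i(0)$ satisfies $|y_i-\sigma_i(y')|\le2w$ on $[\cB]$, and we take $\sigma=(\sigma_{k+1},\dots,\sigma_n)$.
\end{proof}

We now show that the thickness can be crossed along a path which stays at the scale $w$, however small $w$ is compared with the sides of $Q$.

\begin{lemma}\label{vertical}
If $w>0$, there are a unit vector $\nu\in\{0\}\times\R^{n-k}$ and a path $\beta:[0,1]\to\A^{64N}$ such that
\begin{equation}\label{beta}
\beta(0)=\id,\qquad \big|[\beta(s)]\big|\le2w\ \text{ for all $s$},\qquad \big|[\beta(1)]-w\nu\big|\le50\eps w .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We construct a spiral. Choose $a\in\cC$ and $\xi^*\in7MQ$ such that $v:=E(\xi^*)-[a]$ satisfies
\[
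v'=0,\qquad w/2\le|v|\le w .
\]
Then $\xi^*\in[a]'+Q\subset5MQ$. Let $g_s$, $0\le s\le1$, be a path which goes from $g_0=a$ to $\id$ inside $\cC$, and then to $g_1=\Gamma(\xi^*)$ along the image under $\Gamma$ of the segment from $0$ to $\xi^*$. We have $g_s\in\A^{3N}$ and $[g_s]'\in6MQ$, by Lemma~\ref{enlarged} and \eqref{chart}.

Put $h:=g_0^{-1}g_1\in\A^{4N}$. By \eqref{diff}, $|[h]-v|\le\eps w$, so $|[h]|\le2w$. For $j=0,\dots,7$ and $0\le s\le1$ define
\[
g_{j+s}:=g_sh^j\in\A^{31N},\qquad c(j+s):=[g_s]'\in6MQ .
\]
Both maps are well defined and continuous on $[0,8]$, because $g_1=g_0h$ and $[g_1]'=[g_0]'$. By \eqref{power},
\[
\big|[g_{j+s}]-[g_s]-jv\big|\le j\eps\big|[h]\big|+j\big|[h]-v\big|\le21\eps w .
\]
Since $v'=0$ and $[g_1]=[a]+v$, we obtain
\begin{equation}\label{spiral}
\big|[g_t]'-c(t)\big|\le21\eps w\quad(0\le t\le8),\qquad \big|[g_8]-[a]-8v\big|\le21\eps w .
\end{equation}

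\emph{Step 2.} We follow the spiral with the chart. Apply Lemma~\ref{lift}(ii) to $c$, with $T=8$ and $\alpha=\eps w$, and let
\[
Z(\tau):=[g_{t(\tau)}]-E(\xi(\tau))\qquad(0\le\tau\le1).
\]
Then $Z(0)'=0$, and $|Z(\tau)'|\le22\eps w$ for all $\tau$ by \eqref{spiral}. At the endpoints we have the exact equalities $E(\xi(0))'=E(\xi(1))'=[a]'$. Since $a\in\cC$, both $E(\xi(0))$ and $E(\xi(1))$ are within $w$ of $[a]$. Consequently
\[
|Z(0)|\le w,\qquad |Z(1)|\ge8|v|-21\eps w-w\ge2w .
\]
Hence there is a first time $\tau_1>0$ at which $\Delta:=Z(\tau_1)-Z(0)$ has length $w$. On $[0,\tau_1]$ we have $|Z(\tau)-Z(0)|\le w$ and $|Z(\tau)|\le2w$. As $|\Delta'|\le22\eps w<w$, the unit vector $\nu:=(0,\Delta''/|\Delta''|)$ is well defined, and
\begin{equation}\label{Delta}
|\Delta-w\nu|\le|\Delta'|+(w-|\Delta''|)\le2|\Delta'|\le44\eps w .
\end{equation}

\emph{Step 3.} We realize $Z(\tau)-Z(0)$ as a displacement. For $0\le\tau\le\tau_1$ let
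\[
f_\tau:=\Gamma(\xi(\tau))^{-1}g_{t(\tau)}\in\A^{32N}.
\]
By \eqref{diff}, $|[f_\tau]-Z(\tau)|\le2\eps w$. In particular $|[f_\tau]-[f_0]|\le2w$, and a second application of \eqref{diff} gives
\[
\big|[f_0^{-1}f_\tau]-(Z(\tau)-Z(0))\big|\le6\eps w .
\]
Together with \eqref{Delta}, this shows that $\beta(s):=f_0^{-1}f_{s\tau_1}$ satisfies \eqref{beta}.
\end{proof}

\subsection{Adding one direction at a time}

A path satisfying \eqref{beta} can be prolonged to a long, roughly straight one.

\begin{lemma}\label{straight}
Let $\A$ be admissible, let $M,N$ be positive integers, and assume that $\delta\le\eps:=1/(100M)$ on $\A^{(M+1)N}$. Let $\beta:[0,1]\to\A^N$ be a path satisfying \eqref{beta} for some $w>0$ and some unit vector $\nu\in\R^n$. Then $\beta$ extends to a path $[-M,M]\to\A^{(M+1)N}$ such that
\[
\big|[\beta(t)]-tw\nu\big|\le4w\qquad\text{for $|t|\le M$.}
\]
\end{lemma}

\begin{proof}
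Let $h:=\beta(1)$, and set $\beta(j+s):=\beta(s)h^j$ for integers $-M\le j<M$ and $0\le s\le1$. This is continuous because $\beta(0)=\id$. By \eqref{power},
\[
\big|[\beta(j+s)]-(j+s)w\nu\big|\le\big|[\beta(s)]\big|+w+M\eps\big|[h]\big|+M\big|[h]-w\nu\big|\le(3+52M\eps)w\le4w.\qedhere
\]
\end{proof}

By a \emph{$k$-shear} we mean a map $S(y)=(y',y''+\sigma(y'))$, where $\sigma:\R^k\to\R^{n-k}$ is Lipschitz and $\sigma(0)=0$. Note that $\delta(S)=\delta(S^{-1})=\Lip\sigma$.

\begin{proposition}\label{step}
Assume \eqref{standing} and let $\wt M:=M/\kappa$. There are a $k$-shear $S$ with $\delta(S)\le24n/M$ and an orthogonal map $O$ fixing $e_1,\dots,e_k$ such that $\Psi:=(SO)^{-1}$ has the following properties.
\begin{itemize}
\item[(i)] The admissible set $\wt\A:=\Psi\A\Psi^{-1}$ has a $(k+1)$-chart of type $(\wt M,100MN)$.
\item[(ii)] If $\delta(g)\le1/(100M)$, then $\delta(\Psi g\Psi^{-1})\le1/(100\wt M)$.
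\end{itemize}
\end{proposition}

\begin{proof}
Let $S$ be the shear given by the function $\sigma$ of Lemma~\ref{graph}. If $w>0$, take $\nu$ and $\beta$ from Lemma~\ref{vertical}, and extend $\beta$ by Lemma~\ref{straight}, with $64N$ in place of $N$. If $w=0$, take $\nu=e_{k+1}$ and $\beta\equiv\id$. Choose $O$ with $Oe_{k+1}=\nu$.

The map $\Psi$ is $2$-Lipschitz and fixes the origin, so $[\Psi g\Psi^{-1}]=\Psi([g])$. Since $\nu'=0$, it also satisfies
\begin{equation}\label{equiv}
\Psi(y+t\nu)=\Psi(y)+te_{k+1}\qquad\text{for all $y\in\R^n$, $t\in\R$.}
\end{equation}
Moreover $\Psi(y)'=y'$ and $|\Psi(y)''|=|y''-\sigma(y')|$. Hence \eqref{chart} and Lemma~\ref{graph} give
\begin{equation}\label{flattened}
[\wt\A]\subset Q\times D^{n-k}(2nw),\qquad \Psi(E(\xi))-(\xi,0)\in Q\times D^{n-k}(2nw)\quad(\xi\in MQ).
\end{equation}

Define the new sides by
\[
\wt\rho_i:=72n\rho_i\quad(i\le k),\qquad \wt\rho_{k+1}:=12nw .
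\]
They are nonincreasing because $w\le6\rho_k$. The corresponding sets $\wt Q$ and $\wt R$ satisfy
\[
7\wt M\wt Q\subset MQ\times[-Mw,Mw],\qquad 72nQ\times D^{n-k}(12nw)\subset\wt R,
\]
the first inclusion because $504n\le\kappa$. In particular $[\wt\A]\subset\wt R$. For $\xi\in MQ$ and $|t|\le M$ put
\[
\wt\Gamma(\xi,tw):=\Psi\,\Gamma(\xi)\beta(t)\,\Psi^{-1}.
\]
This map is continuous and $\wt\Gamma(0)=\id$. Its values are products of $N+64(M+1)N\le100MN$ elements of $\wt\A$. By \eqref{sum} and Lemma~\ref{straight},
\[
\big|[\Gamma(\xi)\beta(t)]-E(\xi)-tw\nu\big|\le\eps(M+4)w+4w\le5w .
\]
Applying $\Psi$ and using \eqref{equiv}, we get
\[
\big|[\wt\Gamma(\xi,tw)]-\Psi(E(\xi))-twe_{k+1}\big|\le10w .
\]
Now \eqref{flattened} and $10w\le60\rho_k$ show that
\[
[\wt\Gamma(\xi,tw)]-(\xi,tw,0)\in61Q\times D^{n-k}\big((2n+10)w\big)\subset\wt R .
\]
So the restriction of $\wt\Gamma$ to $7\wt M\wt Q$ gives the chart required in (i).

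For (ii), let $\lambda:=24n/M$, so that $\eps\le\lambda\le1/10$. Conjugation by an orthogonal map does not change $\delta$. Thus \eqref{submult} yields
\[
\delta(\Psi g\Psi^{-1})\le(1+\lambda)^3-1\le4\lambda\le\frac{100n}M=\frac1{100\wt M}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abstract}]
If $[\A]=\{0\}$, take $P=\{0\}$. Assume from now on that this is not the case.

\emph{Step 1.} We find a $1$-chart. Choose $h\in\A$ such that $w:=|[h]|$ satisfies $[\A]\subset D^n(2w)$. Let $O_0$ be an orthogonal map with $O_0e_1=[h]/w$, and let $\A_1:=O_0^{-1}\A O_0$. Any path $\beta$ in $\A_1$ from $\id$ to $O_0^{-1}hO_0$ satisfies \eqref{beta} with $\nu=e_1$. Extend it by Lemma~\ref{straight}, with $M=M_0$ and $N=1$. Since $28M_1\le M_0$, the choices $\rho_1:=4w$ and $\Gamma(\xi):=\beta(\xi/w)$ define a $1$-chart of type $(M_1,N_1)$ for $\A_1$.

\emph{Step 2.} Let $1\le k<n$. Suppose that $\A_k$ has a $k$-chart of type $(M_k,N_k)$ and that $\delta\le1/(100M_k)$ on $\A_k^{N_n}$; both are true for $k=1$. Since $100M_kN_k\le N_{k+1}\le N_n$, assumption \eqref{standing} holds. Proposition~\ref{step} provides $S_k$ and $O_k$ such that
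\[
\A_{k+1}:=(S_kO_k)^{-1}\A_k\,(S_kO_k)
\]
has the same two properties with $k+1$ in place of $k$.

We end up with an $n$-chart for $\A_n$. For this chart $R=Q$, so \eqref{chart} and Lemma~\ref{lift}(i) give $[\A_n]\subset Q\subset[\A_n^{N_n}]$. The map $\Phi:=O_0S_1O_1\cdots S_{n-1}O_{n-1}$ fixes the origin and $\A=\Phi\A_n\Phi^{-1}$. Therefore
\[
[\A]\subset\Phi(Q)\subset[\A^{N_n}].
\]

\emph{Step 3.} It remains to check that $\Phi$ has the form required in Definition~\ref{box}. Let $W_k:=O_k\cdots O_{n-1}$ and $T_k:=W_k^{-1}S_kW_k$. Then $\Phi=W_0T_1\cdots T_{n-1}$. The orthogonal map $W_k$ fixes $e_1,\dots,e_k$, so $T_k$ is a $k$-shear with $\delta(T_k)=\delta(S_k)$. Consequently $T_1\cdots T_{n-1}=\id+\psi$, where $\psi(0)=0$ and each $\psi_j$ depends only on the first $j-1$ variables. Finally $\sum_{k=1}^{n-1}24n/M_k\le48n\eta/\kappa\le\eta/200$, and \eqref{submult} gives $\Lip\psi\le e^{\eta/200}-1\le\eta$.
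\end{proof}

\section{Volume of balls and regularity of orbits}

In this section $\cH$ satisfies \eqref{lip}, and $C_1=C_1(n)$ denotes the constant of Theorem~\ref{main} for $\eta=1/(4n)$.

\subsection{Controllability and volume}

\begin{proof}[Proof of Theorem~\ref{volume}]
(i) Order the vectors so that the lengths $\ell_j:=|v_j|$ are nonincreasing, and write $\theta=\theta(v)$. Let $A$ be the matrix with columns $v_j/\ell_j$. Then $|\det A|=\theta$, $\|A\|\le\sqrt n$ and $\|A^{-1}\|\le n^{(n-1)/2}/\theta$. The fields $y\mapsto A^{-1}X(x+Ay)$ have Lipschitz constant at most $n^{n/2}L/\theta$, and their balls about the origin are the sets $A^{-1}(B(x,s)-x)$. If $C\ge n^{n/2}C_1$, Theorem~\ref{main} applies to these fields at radius $r$. We obtain a $1/(4n)$-box $P=\Phi(Q)$ centered at the origin such that
\begin{equation}\label{twisted}
\ell_1e_1,\dots,\ell_ne_n\in P,\qquad x+AP\subset B(x,C_1r).
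\end{equation}

We claim that $\rho_k\ge\ell_k/(2n)$ for all $k$. Let $\xi^j:=\Phi^{-1}(\ell_je_j)\in Q$ and $u_j:=U^{-1}e_j$, with $U$ as in Definition~\ref{box}. Then $|\xi^j|\le2\ell_j$, and so $|\xi^j-\ell_ju_j|=|\psi(\xi^j)|\le\ell_j/(2n)$. Let $\pi$ be the orthogonal projection onto the span of $e_k,\dots,e_n$. Its kernel has dimension $k-1$ and the $u_j$ are orthonormal, so $\sum_{j\le k}|\pi u_j|^2\ge1$. Choose $j\le k$ with $|\pi u_j|\ge1/\sqrt n$. Then
\[
\sqrt n\,\rho_k\ge|\pi\xi^j|\ge\ell_j\Big(\frac1{\sqrt n}-\frac1{2n}\Big)\ge\frac{\ell_k}{2\sqrt n},
\]
which proves the claim. It follows that $|P|=\prod_k2\rho_k\ge n^{-n}\ell_1\cdots\ell_n$ and $P\supset D^n(\ell_n/(4n))$. Both assertions now follow from \eqref{twisted} and the bounds on $A$.

(ii) We may assume $C\ge2$, so that $Lr\le1/2$. The lower bound is then (i) at radius $r/C$. For the upper bound, take a $1/(4n)$-box $P=\Phi(Q)$ centered at $x$ with $B(x,r)\subset P\subset B(x,C_1r)$. There is nothing to prove if $\rho_n=0$. Otherwise let $v_k:=\Phi(\rho_ke_k)-x$. The matrix with columns $U^{-1}v_k$ is triangular with diagonal entries $\rho_k$, and $|v_k|\le(1+\frac1{4n})\rho_k$. Hence $|\det(v_1,\dots,v_n)|=\rho_1\cdots\rho_n$ and $\theta(v)\ge1/2$. We conclude that $|B(x,r)|\le|P|\le2^n\Lambda(x,C_1r)$.
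\end{proof}

Axiomatic treatments of Lipschitz fields, such as \cite{GN}, assume both the doubling property and the continuity of the distance. The next result shows that the first implies the second, provided that balls are not null sets.

\begin{corollary}\label{steinhaus}
Let $C_1Lr\le1$ and $|B(x,r)|>0$. Then $B(x,C_1r)$ contains the Euclidean ball with center $x$ and radius $c\,|B(x,r)|/(\mu(x)r)^{n-1}$, where $c=c(n)>0$. In particular, $d$ is finite and continuous on $\R^n\times\R^n$ if and only if all its balls have positive measure.
\end{corollary}

\begin{proof}
Take the box used in the proof of Theorem~\ref{volume}(ii). By \eqref{size}, $\rho_1\le2|\Phi(\rho_1e_1)-x|\le6C_1\mu(x)r$. Moreover $|B(x,r)|\le2^n\rho_1^{n-1}\rho_n$ and $P\supset x+D^n(\rho_n/2)$. This proves the first assertion. If all balls have positive measure, it follows that $\tau_d$ is the Euclidean topology. Orbits are then open, so there is only one, and $d$ is finite and continuous. The converse is clear.
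\end{proof}

Antonelli, Le Donne and Nicolussi Golo \cite{ALN} proved the convergence of Lipschitz control distances, on manifolds and with varying norms, when the limit family satisfies a degree hypothesis. In our setting the continuity of the limit distance is enough.

\begin{corollary}\label{stable}
Let $\cH=\{X_\alpha\}$ and $\cH_i=\{X^i_\alpha\}$, $i\ge1$, satisfy \eqref{lip} with the same $L$, and assume that $\sup_\alpha|X^i_\alpha-X_\alpha|\to0$ locally uniformly. If all balls of $\cH$ have positive measure, then the distances $d_i$ of $\cH_i$ converge to $d$ uniformly on compact subsets of $\R^n\times\R^n$.
\end{corollary}

\begin{proof}
Consider compositions of flows of bounded total time, with initial points in a bounded set. By Gronwall's inequality, replacing each $X_\alpha$ with $X_\alpha^i$ moves the endpoint by an amount which tends to zero uniformly as $i\to\infty$.

Fix $z$ and a small $r>0$. By Corollary~\ref{steinhaus}, $d$ is continuous, so there is $\rho>0$ with $z+\rho e_j\in B(z,r)$ for all $j$. The $d_i$-ball with center $z$ and radius $r$ then contains points $z+v^i_j$ with $v^i_j\to\rho e_j$. By Theorem~\ref{volume}(i), for large $i$ the $d_i$-ball of radius $Cr$ contains a Euclidean neighborhood of $z$ independent of $i$. Since $r$ is arbitrary, $z_i\to z$ implies $d_i(z_i,z)\to0$.

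Now let $x_i\to x$ and $y_i\to y$. If $y\in\cG_\ell x$, there are $z_i\to y$ with $d_i(x,z_i)\le\ell$. Hence $\limsup d_i(x_i,y_i)\le d(x,y)$. Conversely, if $d_i(x_i,y_i)<\ell$ along a subsequence, there are $z_i\to y$ with $d(x_i,z_i)\le\ell$, and so $d(x,y)\le\ell$. Thus $d_i(x_i,y_i)\to d(x,y)$. As $d$ is continuous, this is equivalent to the assertion.
\end{proof}

\subsection{Small balls and orbits}

\begin{proof}[Proof of Theorem~\ref{orbits}]
(i) Fix $x$. For each $\eta$ and all small $r$, let $P_{r,\eta}$ be a box given by Theorem~\ref{main}. In terms of Hausdorff dimension,
\[
\dim B(x,r)\le\dim P_{r,\eta}\le\dim B(x,C(n,\eta)r).
\]
By monotonicity the outer terms have a common limit $p=p_x$ as $r\to0$. The middle term is an integer. Hence, for each fixed $\eta$, the box $P_{r,\eta}$ has dimension $p$ for all small $r$. Choose $r_x$ with $\dim P_{r_x,1/2}=p$, and let $\Sigma_x$ be the $p$-dimensional Lipschitz graph which contains this box, as in Section~\ref{prelim}.

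Let $r\le r_x$ and $y\in B(x,r)$, say $y=g(x)$ with $g\in\cG_t$ and $t<r$. There is a $p$-dimensional box $P$ centered at $x$ and contained in $B(x,r-t)$. Then $g(P)\subset B(x,r)\subset\Sigma_x$. By invariance of domain, $g(P)$ is a neighborhood of $y$ in $\Sigma_x$. Thus $B(x,r)$ is open in $\Sigma_x$.

By \eqref{flat}, for each $\eta$ there are a $p$-dimensional subspace $V_\eta$ and a radius $r>0$ such that $\dist(y-z,V_\eta)\le2\eta|y-z|$ for all $y,z\in B(x,r)$. This ball is a neighborhood of $x$ in $\Sigma_x$. Taking for $T$ a limit point of $V_\eta$ as $\eta\to0$, we see that $\Sigma_x$ is strictly differentiable at $x$.

(ii) We first show that, for $t>0$ small depending on $x$,
\begin{equation}\label{closure}
y\in\overline{\cG_tx}\quad\Longrightarrow\quad d(x,y)\le t,
\end{equation}
where the closure is Euclidean. Since $\cG_tx\subset B(x,2t)$ and boxes are compact, Theorem~\ref{main} gives $y\in B(x,2C_1t)$. Take $g_i\in\cG_t$ with $g_i(x)\to y$, and let $z_i:=g_i^{-1}(y)$. If $(2C_1+1)t\le r_x$, then $z_i\in B(x,r_x)\subset\Sigma_x$. Moreover $|z_i-x|\le e^{Lt}|y-g_i(x)|\to0$. By (i), $d(x,z_i)\to0$. Since $d(z_i,y)\le t$, we get \eqref{closure}.

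Let $\gamma:[0,\ell]\to\R^n$ be subunit. Its subarcs, run in either direction, are subunit too. By Lemma~\ref{relax} and \eqref{closure}, each $t\in[0,\ell]$ has a neighborhood in which $d(\gamma(t),\gamma(s))\le|s-t|$. Let $t^*$ be the supremum of the set of all $t$ with $d(\gamma(0),\gamma(t))\le t$. The local estimate at $t^*$ shows first that $t^*$ belongs to this set, and then that $t^*=\ell$. Hence $d\le\dcc$.

(iii) Clearly (a) implies (b). Assume (b) and let $x\in\cO$. On a $\tau_d$-compact set, $\tau_d$ agrees with the coarser Euclidean topology. So the two agree on $B(x,r)$ for some $r\le r_x$. If $z\in B(x,r)$ and $s$ is small, then $B(z,s)$ is therefore open in $\Sigma_x$, and $p_z=p_x$. Integral curves are $\tau_d$-continuous, so $(\cO,\tau_d)$ is connected, and (c) follows.

Assume (c), with $p_x\equiv p$, and let $x\in\cO$ and $z\in B(x,r_x)$. For small $s$ the ball $B(z,s)$ is open in $\Sigma_z$ and contained in $\Sigma_x$. Both graphs have dimension $p$, so $B(z,s)$ is open in $\Sigma_x$ by invariance of domain. This has two consequences. First, $\tau_d$ is the Euclidean topology on $B(x,r_x)$. Second, $\Sigma_x$ coincides with $\Sigma_z$ near $z$, and is therefore strictly differentiable at $z$. Hence $B(x,r_x)$ is a $C^1$ graph, and (a) holds.
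\end{proof}

We close with examples which delimit the results.

\begin{example}\label{circle}
Let $\omega$ be a concave increasing modulus of continuity. In $\R^2$ consider the single field
\[
X(y)=\omega(|y|)\frac{(-y_2,y_1)}{|y|},\qquad X(0)=0,
\]
which has modulus of continuity $3\omega$. The orbit of $x\ne0$ is a circle, with period $2\pi|x|/\omega(|x|)$. Suppose that $\omega(t)/t\to\infty$ as $t\to0$. Then for every $r>0$ there is $x$ such that $B(x,s)$ is the whole circle for all $s\ge r$. No contractible set lies between two of these balls. So Lipschitz continuity cannot be weakened in Theorem~\ref{main}, even if $C$ is allowed to depend on the family.

The choice $\omega(t)=Lt$ shows that a bound on $Lr$ is necessary. In this case the chords from $x$ to $e^{\pm rX/2}x$ have $\theta=\sin(Lr/2)$ for small $Lr$, while all balls are null sets. So the threshold in Theorem~\ref{volume}(i) has the right order.
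\end{example}

\begin{example}
The balls of the single field $\partial_1+y_1\partial_2$ are arcs of parabolas, so the bending term $\psi$ cannot be omitted. For the pair $\partial_1$, $e^{-1/y_1^2}\partial_2$ we have $0<|B(0,r)|\le4r^2e^{-1/r^2}$. So the doubling property may fail, and the volumes of the two balls in Theorem~\ref{main} need not be comparable.
\end{example}

\begin{example}\label{crease}
Write $t^\pm=\max\{\pm t,0\}$ and consider, near the origin of $\R^3$,
\[
X=\partial_1+2y_1^+|y_2|\,\partial_3,\qquad Y=y_1^-\,\partial_2 .
\]
Both flows preserve the surface $y_3=(y_1^+)^2|y_2|$. Moving along $-X$, then $\pm Y$, then $X$, we see that each ball $B(0,r)$ contains a neighborhood of the origin in this surface. Hence no ball $B(0,r)$ is a $C^1$ submanifold.
\end{example}

\begin{example}\label{exactlyC1}
Let $f$ be any compactly supported $C^1$ function on $\R$. Write $f=\sum_{j\ge0}f_j$, with $f_j\in C_c^\infty$ and $\|f_j\|_{C^1}\le8^{-j}$ for $j\ge1$. Take $\chi\in C^\infty_c(-1,1)$ with $\chi(0)=1$, and put
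\[
u(y_1,y_2):=\sum_{j\ge0}\chi(2^jy_1)f_j(y_2).
\]
Then $u$ is $C^1$ with bounded gradient, and $\partial_1u$ is Lipschitz. On $\{|y_1|\ge t\}$, $t>0$, the sum is finite, so $m(t):=\sup_{|y_1|\ge t}|\nabla\partial_2u|<\infty$. Let $a(y_1):=\int_0^{\min\{|y_1|,1\}}(1+m(t))^{-1}dt$. Then $a|\nabla\partial_2u|\le1$ for $y_1\ne0$, and the fields
\[
X=\partial_1+(\partial_1u)\,\partial_3,\qquad Y=a(y_1)\big(\partial_2+(\partial_2u)\,\partial_3\big)
\]
are Lipschitz. Since $a>0$ for $y_1\ne0$, the graph of $u$ is an orbit on which $p_x\equiv2$. Its section at $y_1=0$ is the graph of $f$. Thus no modulus of continuity for the tangent spaces can be asserted in Theorem~\ref{orbits}(iii).
\end{example}

\begin{remark}
Flows are almost translations only for short times. Accordingly, when $p_x$ is not constant, Theorem~\ref{orbits} describes the small balls but makes no claim about a manifold structure on the whole orbit.

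Our proof gives $C(n,\eta)=2\big(100(10^4n)^n\lceil1/\eta\rceil\big)^{n+1}$. It would be interesting to know the true growth of this constant with the dimension.
\end{remark}

\appendix
\section{Appendix}

The approximation lemma used in the proof of Theorem~\ref{orbits}(ii) is a case of the Filippov--Wa\.zewski relaxation theorem. We include a proof which covers infinite families.

\begin{lemma}\label{relax}
If $\gamma:[0,\ell]\to\R^n$ is subunit, then $\gamma(\ell)$ belongs to the Euclidean closure of $\cG_\ell\gamma(0)$.
\end{lemma}

\begin{proof}
Assume $\ell>0$. Let $J$ be a positive integer, $\tau:=\ell/J$ and $y_j:=\gamma(j\tau)$. Below, $c$ denotes constants independent of $J$ and $j$. By \eqref{lip}, $\gamma$ is Lipschitz and $K(y)\subset K(z)+D^n(L|y-z|)$ for all $y,z$. Averaging $\dot\gamma$, we find that $(y_{j+1}-y_j)/\tau$ belongs to the closed convex set $K(y_j)+D^n(c\tau)$. So there are finitely many $X_i\in\cH$ and $t_i\in\R$ with
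\[
\sum_i|t_i|\le\tau,\qquad \Big|y_{j+1}-y_j-\sum_it_iX_i(y_j)\Big|\le c\tau^2 .
\]
Let $g_j\in\cG_\tau$ be the composition of the flows $e^{t_iX_i}$. By \eqref{size}, the corresponding trajectory from $y_j$ stays within $c\tau$ of $y_j$. Hence $|g_j(y_j)-y_j-\sum_it_iX_i(y_j)|\le c\tau^2$, and so $|g_j(y_j)-y_{j+1}|\le c\tau^2$. Each $g_j$ is $e^{L\tau}$-Lipschitz. Therefore
\[
|g_{J-1}\cdots g_0(y_0)-y_J|\le cJe^{L\ell}\tau^2,
\]
which tends to zero as $J\to\infty$.
\end{proof}

\end{document}
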